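# On the Manipulability of Elections with Many Alternatives

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask whether a voting rule can make its manipulations rare by having many alternatives. For a neutral rule with $n$ voters and $k$ alternatives at distance $\varepsilon$ from dictatorship, Isaksson, Kindler and Mossel [IKM12] showed that an $\Omega(\varepsilon^2/(n^3k^{30}))$ fraction of the profiles is manipulable. They left open whether any loss in $k$ is necessary. We prove that it is not: the expected number of voters who can manipulate is at least $c\varepsilon$, for an absolute constant $c>0$. We also show that the total manipulation power is at least $c\varepsilon/k$. Both bounds are optimal up to the value of $c$. Without neutrality they hold with $\varepsilon^{15}$ in place of $\varepsilon$, where $\varepsilon$ is the distance to strategyproofness. The proof pairs a directed Poincaré inequality with the FKG inequality, as Fei and Ferreira Pinto [FF25] did for random walks on monotone sets.

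**Contents.** 1. Introduction · 2. Directed Poincaré inequality for voting rules · 3. From FKG to non-crossing sets · 4. Finding a voter with three options · 5. From three options to dictatorship · A. Technical lemmas

## 1 Introduction

Suppose $n$ voters elect one of $k\ge3$ alternatives. By the Gibbard–Satterthwaite theorem [Gib73, Sat75], every reasonable rule sometimes rewards a voter for lying. How rare can such occasions be? In particular, can they be made rare by putting many alternatives on the ballot?

We consider uniformly random ballots. Let $S_k$ be the set of rankings of $[k]$. A *rule* is a map $f:S_k^n\to[k]$. It is *neutral* if it commutes with renaming the alternatives. The distance between two rules is the fraction of profiles $\sigma\in S_k^n$ on which they differ.

**Definition 1.1** (Manipulation). A ballot $\pi\in S_k$ is *profitable* for voter $i$ at $\sigma$ if $\sigma_i$ ranks $f(\pi,\sigma_{-i})$ strictly above $f(\sigma)$. If such a ballot exists, then $i$ *can manipulate* at $\sigma$, and $\sigma$ is *manipulable*. A rule with no manipulable profile is *strategyproof*. We write

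1. $\varepsilon(f)$ for the distance from $f$ to the nearest strategyproof rule;
2. $N(f)$ for the expected number of voters who can manipulate;
3. $M(f)=\sum_i\mathbb P_{\sigma,\pi}[\pi\text{ is profitable for }i\text{ at }\sigma]$ for the *total manipulation power* [FKKN11].

Two examples indicate what can be hoped for.

**Example 1** (Strategyproof rules). For non-empty $H\subseteq[k]$, let $\mathrm{top}_H(\pi)$ be the member of $H$ ranked highest by $\pi$. The *dictatorships* $\sigma\mapsto\mathrm{top}_H(\sigma_i)$ are strategyproof, as are monotone votes between two fixed alternatives. By Gibbard–Satterthwaite there are no others.

**Example 2** (Overruling the chair). Let $2\le r<n$. Elect the first choice of voter 1, unless voters $2,\dots,r+1$ all prefer her second choice, in which case elect that one. This rule is neutral. Its distance from the rules depending only on voter 1 is $2^{-r}$. Its distance from every other strategyproof rule is at least $1/3$. Hence $\varepsilon(f)=2^{-r}$.

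Only voter 1 can manipulate, and only when she is overruled. A profitable ballot must have her favourite in one of the first two places. Thus $N(f)\le\varepsilon(f)$ and $M(f)\le2\varepsilon(f)/k$.

The first bound for arbitrary $n$ that is polynomial in $1/k$ was the following.

**Theorem 1.2** ([IKM12]). *Let $k\ge4$, and let $f$ be neutral and $\varepsilon$-far from all rules that depend on one voter. Then at least an $\varepsilon^2/(10^4n^3k^{30})$ fraction of the profiles is manipulable.*

Mossel and Rácz [MR15] removed neutrality, with the bound $\varepsilon(f)^{15}/(10^{39}n^{67}k^{166})$. Plurality shows that the fraction can decay polynomially in $n$. The role of $k$ was left open.

**Question 1.3** ([IKM12, Section 1.1]). *Is the dependence on the number of alternatives necessary?*

We answer this question in the negative, with or without neutrality.

**Theorem 1.4.** *There is an absolute constant $c>0$ such that, for all $n\ge1$ and $k\ge3$, every neutral rule satisfies*
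$$N(f)\ge c\,\varepsilon(f)\qquad\text{and}\qquad M(f)\ge c\,\varepsilon(f)/k .$$
*Every rule, neutral or not, satisfies the same bounds with $\varepsilon(f)^{15}$ in place of $\varepsilon(f)$.*

The fraction of manipulable profiles is at least $N(f)/n$, and the hypothesis of Theorem 1.2 implies $\varepsilon(f)\ge\varepsilon/3$. So the bound in that theorem improves to $c\varepsilon/(3n)$. By Example 2, both neutral bounds in Theorem 1.4 are optimal.

### 1.1 The defect of a rule

Both bounds come from one inequality. Voter $i$ can never manipulate a rule exactly when, for each $\sigma_{-i}$, the rule elects her favourite among the outcomes that she can bring about.

**Definition 1.5** (Defect). For each $i$, fix a rule $f^{(i)}$ closest to $f$ among those that voter $i$ can never manipulate. Write
$$f^{(i)}(\sigma)=\mathrm{top}_{H_i(\sigma_{-i})}(\sigma_i),$$
and call $H_i(\sigma_{-i})$ the *option set* of voter $i$. The *defect* of $f$ is $\Delta(f)=\sum_i\mathbb P[f\ne f^{(i)}]$.

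Let $\nu(f)$ be the probability that the winner is not one of the two most frequent winners. Throughout, $\lesssim$ and $\gtrsim$ hide only absolute constants.

**Theorem 1.6.** *Every rule satisfies* $\ \Delta(f)\gtrsim\varepsilon(f)\cdot\max\{\varepsilon(f),\nu(f)\}^{14}$.

A neutral rule has $\nu(f)=1-2/k\ge1/3$. So Theorem 1.4 follows from Theorem 1.6 and the next lemma, which is proved in Appendix A.

**Lemma 1.7.** *Let $q(f)$ be the probability that a random voter at a random profile profits from exchanging a random adjacent pair in her ranking. Then*
$$\Delta(f)\le N(f),\qquad\Delta(f)\le4k\,M(f),\qquad\Delta(f)\le5nk^3q(f).$$

The third inequality gives $q(f)\gtrsim\varepsilon(f)^{15}/(nk^3)$. The corresponding bound in [MR15], which permutes four adjacent alternatives, is $\varepsilon(f)^{15}/(10^{41}n^{68}k^{167})$.

### 1.2 Proof overview: previous work

For $k=3$, Friedgut, Kalai, Keller and Nisan [FKKN11] combine a directed isoperimetric inequality with Harris's inequality. They show that the choice between two alternatives barely depends on the third, and then apply a quantitative Arrow theorem.

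For larger $k$, the proofs in [IKM12, MR15] locate two large boundaries, each between a pair of outcomes. They then show that these boundaries meet, using canonical paths or reverse hypercontractivity. Selecting the pairs already costs a power of $k$, since each alternative may win with probability only $1/k$. To avoid this loss, one has to treat all alternatives at once.

### 1.3 Proof overview: our work

Our starting point is the way Fei and Ferreira Pinto [FF25], building on Ding and Mossel [DM14], bound the spectral gap of a monotone set. Their directed Poincaré inequality, proved by a nonlinear heat flow, shows that a function of small energy and its negative are both close to increasing functions. An FKG-type inequality shows that increasing functions cannot be so strongly anticorrelated. Neither step depends on the dimension. We run this argument in a space with one coordinate for each pair of a voter and an alternative.

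| Random walks [FF25] | Voting rules |
|---|---|
| a function and its negative | the $k$ events $\{f=a\}$ |
| Dirichlet energy | defect |
| variance | distance to strategyproofness |
| directed heat flow on the hypercube | directed heat flow on rankings |
| FKG limits anticorrelation | FKG forbids crossings (Lemma 3.3) |

From now on we fix $f$ and write $\varepsilon=\varepsilon(f)$, $\nu=\nu(f)$ and $\delta=4\Delta(f)$.

**Directed Poincaré inequality.** Let $L_a(\pi)$ be the set of alternatives that $\pi$ ranks below $a$. The relevant order is the one from the Muller–Satterthwaite theorem [MS77].

**Definition 1.8.** An event $A\subseteq S_k^n$ is *$a$-monotone* if $\sigma\in A$ and $L_a(\sigma_i)\subseteq L_a(\sigma_i')$ for all $i$ imply $\sigma'\in A$.

**Theorem 1.9** (Directed Poincaré inequality). *There are events $A_1,\dots,A_k$, with $A_a$ being $a$-monotone, such that*
$$\sum_a\mathbb P\big[A_a\,\triangle\,\{f=a\}\big]\le\delta .$$

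**A dimension argument.** We divide the alternatives into three parties. Once the voters' utilities for one party are fixed, each rival party has a set of utilities with which it defeats the first. FKG forces these sets to be almost nested, so they form a one-dimensional family. On the other hand, the sets are described by comparisons with one threshold per voter. If two voters mattered, the family would be at least two-dimensional. So a single voter can choose among all three parties.

To state the conclusion, let $p_i=\mathbb P[\,|H_i(\sigma_{-i})|\ge3\,]$.

**Theorem 1.10.** *There is an absolute constant $c_0>0$ such that, if $\delta\le c_0\nu^{15}$, then $p_i\gtrsim\nu^7$ for some voter $i$.*

**Three options make a dictator.** An option set barely changes when we resample the other ballots while keeping all comparisons with one of the options. Resampling in this way for three different alternatives has a constant spectral gap. This gives the last step.

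**Theorem 1.11.** *Every voter $i$ satisfies $p_i\,\varepsilon\lesssim\delta$.*

### 1.4 The case of small $\nu$: rules with almost two outcomes

When $\nu$ is small, we compare $f$ with a vote between two alternatives.

**Proposition 1.12.** $\varepsilon\le5(\nu+\delta)$.

*Proof of Theorem 1.6 assuming Theorems 1.10 and 1.11 and Proposition 1.12.* We are done if $\delta\ge\varepsilon/10$. Otherwise $\nu\ge\varepsilon/10$, so it suffices to show $\delta\gtrsim\varepsilon\nu^{14}$. This holds if $\delta>c_0\nu^{15}$. If $\delta\le c_0\nu^{15}$, the two theorems give $\delta\gtrsim\varepsilon\nu^7$. ∎

In this regime a linear bound is false.

**Example 3** (Two challengers). Take two disjoint committees of $r\ge2$ voters each. Elect 2 if the first committee unanimously prefers 2 to 1. Otherwise elect 3 if the second unanimously prefers 3 to 1. Otherwise elect 1.

Each of the three outcomes has probability at least $2^{-r-1}$, and outcome 1 has probability at least $9/16$. By Example 1, $\varepsilon\ge2^{-r-1}$. Only a member of the first committee can manipulate, and only when the other $2r-1$ members all support their challengers. So $N(f)\le2r\cdot4^{-r}$.

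### 1.5 Open problems

**The exponent.** We do not determine the best exponent for general rules. By Example 3 it lies between 2 and 15. For $k=3$, [FKKN11] obtain the exponent 6, with distance measured from all one-voter and two-valued rules.

**Manipulable profiles.** Our bounds on $N$ and $M$ are tight for neutral rules. We do not claim this for the resulting bound $c\varepsilon/n$ on the fraction of manipulable profiles. What is the best bound on that fraction that is uniform in $k$?

### 1.6 Related work

**Quantitative Gibbard–Satterthwaite theorems.** For neutral rules and $k=3$, [FKKN11] prove $M(f)\gtrsim\varepsilon^2$. They conjecture that their theorem extends to more alternatives, perhaps with a polynomial loss in $k$. Theorem 1.4 and Example 2 show that the loss is exactly a factor of order $k$. Xia and Conitzer [XC08] treat constant $k$ under additional axioms. Dobzinski and Procaccia [DP08] treat Pareto optimal rules for two voters, with a loss of $k^8$.

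**Sources of the tools.** The directed heat flow is due to Yoshida [Yos16], and we use its monotone equilibrium as in [FF25]. Repairing one coordinate at a time by an order-preserving map is standard in monotonicity testing [GGLRS00, Fer23]. As noted above, directed isoperimetry and FKG were already combined in voting by [FKKN11]. Option sets come from Barberà and Peleg [BP90]. Comparing two sets through their top elements in a random order is Broder's min-hash [Bro97].

### 1.7 Organization of the paper

Section 2 proves Theorem 1.9, on which everything else rests. Sections 3 and 4 prove Theorem 1.10. Section 5, which is independent of Sections 3 and 4, proves Theorem 1.11 and Proposition 1.12.

**Notation.** Norms and expectations refer to the uniform measure. For a subset $B$ of a unit cube, $|B|$ is its volume. Alternatives are numbered in decreasing order of winning probability. Given the events of Theorem 1.9, let $\mathcal E$ be the event that $\{a:\sigma\in A_a\}\ne\{f(\sigma)\}$. Then $\mathbb P[\mathcal E]\le\delta$, and $A_a\cap A_b\subseteq\mathcal E$ for $a\ne b$.

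## 2 Directed Poincaré inequality for voting rules

This section proves Theorem 1.9. Let $(V,E)$ be a finite directed graph. A function $g:V\to\mathbb R$ is *monotone* if $g(v)\le g(w)$ for all $(v,w)\in E$. The directed Laplacian is
$$\mathscr L^-g=\tfrac12\sum_{(v,w)\in E}(g(v)-g(w))^+(e_w-e_v),$$
where $e_v$ is the indicator of $v$.

We use the following facts from [FF25, Section 4]. The equation $g_t'=\mathscr L^-g_t$ with $g_0=g$ has a unique solution. As $t\to\infty$, it converges to a monotone function $P_\infty g$. If $g$ is monotone, then $P_\infty g=g$.

**Lemma 2.1.** *For all $g,\tilde g$ we have $\sum_v(P_\infty g-P_\infty\tilde g)^+(v)\le\sum_v(g-\tilde g)^+(v)$. In particular, $P_\infty$ preserves the pointwise order and does not increase $L^1$ distances.*

*Proof.* The function $t\mapsto\sum_v(g_t-\tilde g_t)^+(v)$ is locally Lipschitz. For almost every $t$ its derivative is $\sum_{v\in D}(\mathscr L^-g_t-\mathscr L^-\tilde g_t)(v)$, where $D=\{g_t>\tilde g_t\}$. Only edges with exactly one end in $D$ contribute.

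If $(v,w)$ leaves $D$, then $g_t(v)-g_t(w)\ge\tilde g_t(v)-\tilde g_t(w)$, so $g_t$ loses at least as much along this edge as $\tilde g_t$ does. If $(v,w)$ enters $D$, the inequality is reversed, so $g_t$ gains at most as much. The derivative is therefore non-positive. ∎

*Proof of Theorem 1.9.* Fix $a$. Take $V=S_k$, with an edge $(\pi,\pi')$ whenever $L_a(\pi)\subseteq L_a(\pi')$. For functions on $S_k^n$, let $\Pi_i$ apply $P_\infty$ in coordinate $i$, with the other coordinates fixed. Since $P_\infty$ preserves order, $\Pi_i$ preserves monotonicity in every other coordinate.

Let $f_a$ and $f_a^{(i)}$ be the indicators of $\{f=a\}$ and $\{f^{(i)}=a\}$. Then $g=\Pi_n\cdots\Pi_1f_a$ is monotone in every coordinate and takes values in $[0,1]$.

We have $\mathrm{top}_H(\pi)=a$ exactly when $a\in H\subseteq L_a(\pi)\cup\{a\}$. So $\Pi_i$ fixes $f_a^{(i)}$, and Lemma 2.1 gives $\|f_a-\Pi_if_a\|_1\le2\|f_a-f_a^{(i)}\|_1$. The same lemma gives
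$$\|f_a-\Pi_i\cdots\Pi_1f_a\|_1\le\|f_a-\Pi_if_a\|_1+\|f_a-\Pi_{i-1}\cdots\Pi_1f_a\|_1 .$$
Hence $\|f_a-g\|_1\le2\sum_i\|f_a-f_a^{(i)}\|_1$.

Each level set $\{g>t\}$ is $a$-monotone. Its distance from $\{f=a\}$, averaged over $t\in(0,1)$, equals $\|f_a-g\|_1$. Let $A_a$ be the closest level set. Summing over $a$ finishes the proof, because $\sum_a\|f_a-f_a^{(i)}\|_1=2\,\mathbb P[f\ne f^{(i)}]$. ∎

## 3 From FKG to non-crossing sets

In this section and the next we assume that $\nu>0$ and $\delta\le c_0\nu^{15}$, with $c_0$ sufficiently small. We use FKG in the form due to Harris [Har60, FKG71]: two decreasing events in a unit cube satisfy $|A\cap A'|\ge|A|\,|A'|$.

### 3.1 Parties and champions

Generate the profile from independent uniform utilities $U_{i,a}\in[0,1]$, ignoring ties. Write $U_a=(U_{1,a},\dots,U_{n,a})$. The event $A_a$ is increasing in $U_a$ and decreasing in $U_b$ for $b\ne a$. It depends only on which of the inequalities $U_{i,b}<U_{i,a}$ hold.

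For $j=1,2,3$, let the *party* $T_j$ consist of the alternatives congruent to $j$ modulo 3, and let $m_j=\mathbb P[f\in T_j]$. By the way the alternatives are numbered,
$$m_1\ge1/3,\qquad m_1\ge m_2\ge m_3\ge\nu/3 .\tag{1}$$

Let $x,y,z$ be the arrays of utilities for the three parties. Let $\varphi(x,y,z)\in\{1,2,3\}$ be the party of the winner, and put $G_j=\bigcup_{a\in T_j}A_a$. We give the definitions and the next three lemmas for the first party. They apply equally to the other two.

For each $x$, the *champion* $a(x)$ is the first alternative in $T_1$ that maximizes $\mathbb P[A_a\mid x]$. Define
$$u(x)=U_{a(x)},\qquad h(x)=\mathbb P[A_{a(x)}\mid x],\qquad e(x)=\mathbb P[\mathcal E\mid x].$$
Let $\rho=\rho_1$ be the measure $h(x)\,dx$. It is dominated by the uniform measure.

**Lemma 3.1.** *The total mass of $\rho$ is at least $m_1-5\sqrt\delta$.*

*Proof.* Fix $x$ and let $w=\mathbb P[f\in T_1\mid x]$. Each $a\in T_1$ wins with conditional probability at most $h+e$. So we can greedily split $T_1$ into two classes that each win with conditional probability at least $(w-h-e)/2$.

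Take the union of the events $A_a$ over each class. The two unions are decreasing in $(y,z)$, have measure at least $(w-h-3e)/2$, and intersect inside $\mathcal E$. By FKG, $w\le h+3e+2\sqrt e\le h+5\sqrt e$. Now average over $x$. ∎

### 3.2 Blocking sets

The *blocking sets* of $x$ are
$$B(x)=\{y:\mathbb P[A_{a(x)}\mid x,y]<h(x)/4\},\qquad C(x)=\{z:\mathbb P[A_{a(x)}\mid x,z]<h(x)/4\}.$$
We say that their members *beat* $x$. Given $x$, the part of $A_{a(x)}$ with $y\in B$ has measure at most $h/4$, and so does the part with $z\in C$. Hence
$$1-|B|\ge3h/4,\qquad1-|C|\ge3h/4,\qquad(1-|B|)(1-|C|)\ge h/2 .\tag{2}$$

**Lemma 3.2.** *For each $x$ there is a set $K(x)$ of pairs $(y,z)$, containing the section of $\mathcal E$ at $x$, such that $\int|K(x)|\,d\rho\le24\delta$ and, outside $K(x)$,*
$$\varphi=1\Rightarrow y\notin B\text{ and }z\notin C,\qquad\varphi=2\Rightarrow y\in B,\qquad\varphi=3\Rightarrow z\in C .$$
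*In particular, outside $K(x)$ the winning party is 1 on $B^c\times C^c$, is 2 on $B\times C^c$, and is 3 on $B^c\times C$.*

*Proof.* Fix $x$ and regard all events as sets of pairs $(y,z)$. If $h=0$, let $K(x)$ contain every pair. Otherwise let $W=A_{a(x)}$, and let $W^*$ be the union of the other $A_a$ with $a\in T_1$.

FKG in $(y,z)$ gives $|W^*|\le e/h$. For fixed $y$, both $W$ and $G_2$ are decreasing in $z$, so
$$\mathbb P_z[W]\;\mathbb P_z[G_2]\le\mathbb P_z[\mathcal E].\tag{3}$$
Therefore $|G_2\cap\{y\notin B\}|\le4e/h$. Likewise $|G_3\cap\{z\notin C\}|\le4e/h$. Let $K_0$ be the union of these two sets, $W^*$ and $\mathcal E$. Then $|K_0|\le10e/h$.

Now fix $y\in B$. Every pair $(y,z)$ with $z\notin C$ lies in $W\cup G_2\cup K_0$. By (2), $\mathbb P_z[G_2]\ge h/2-\mathbb P_z[K_0]$. Substituting this in (3) and using $\mathbb P_z[W]<h/4$, we get
$$\tfrac h2\,\mathbb P_z[W]\le\mathbb P_z[\mathcal E]+\tfrac h4\,\mathbb P_z[K_0].$$
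Integrating over $y\in B$ gives $|W\cap\{y\in B\}|\le7e/h$. The same bound holds for $W\cap\{z\in C\}$.

Let $K(x)$ be the union of $K_0$ and these two sets. The three implications hold outside it, and $h|K(x)|\le24e$. ∎

The next lemma says that changing $x$ can rarely help one rival and hurt the other. We abbreviate $B'=B(x')$ and $C'=C(x')$.

**Lemma 3.3** (No crossings). $\displaystyle\iint|B\setminus B'|\cdot|C'\setminus C|\;d\rho(x)\,d\rho(x')\le49\delta$.

*Proof.* Suppose $(y,z)\in(B\setminus B')\times(C'\setminus C)$ lies outside $K(x)\cup K(x')$. By Lemma 3.2, $(x,y,z)\in G_2$ and $(x',y,z)\in G_3$. Both $G_2$ and $G_3$ are decreasing in the utilities of the first party. So such quadruples have measure at most
$$\mathbb E_{y,z}\big[\mathbb P_x[G_2]\,\mathbb P_x[G_3]\big]\le\mathbb P[G_2\cap G_3]\le\delta .$$
The two exceptional sets contribute at most $48\delta$. ∎

### 3.3 A party with two serious rivals

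Lemma 3.3 is useful only when both blocking sets are non-trivial. Write $v(B)=|B|(1-|B|)$, and put $s=\nu^2/4000$.

**Lemma 3.4.** *After renaming the parties, the set $\mathcal G=\{x:v(B(x))\,v(C(x))\ge s\}$ satisfies $\rho(\mathcal G)\ge2s$.*

*Proof.* By (1) and Lemma 3.1, the measure $\rho_1\times\rho_2\times\rho_3$ has total mass at least $\nu^2/216$. Discard the triples that are exceptional in Lemma 3.2 for some party. They have mass at most $72\delta$.

Suppose that neither of $y$ and $z$ beats the other. Given $(y,z)$, the events $A_a$ of their two champions then have probabilities at least $h_2(y)/4$ and $h_3(z)/4$, where $h_j$ is the density of $\rho_j$. Both events are decreasing in $x$, so $h_2(y)h_3(z)\le16\,\mathbb P[\mathcal E\mid y,z]$. Such triples therefore have mass at most $16\delta$. Discard them, and do the same for the other two pairs of parties.

In a remaining triple, the entry of the winning party beats the other two, by Lemma 3.2. One of those two beats the other. So some entry is beaten by both of its rivals. It follows that some party, which we rename as the first, satisfies
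$$\mathbb E_x\big[h\,|B|\,|C|\big]\ge\tfrac13\big(\nu^2/216-120\delta\big)\ge4s .$$
By (2), $h|B||C|\le2v(B)v(C)$. So the points outside $\mathcal G$ contribute at most $2s$ to this expectation. The points of $\mathcal G$ contribute at most $\rho(\mathcal G)$. ∎

## 4 Finding a voter with three options

We now prove Theorem 1.10 by estimating, in two ways, the mass of the points $x'$ whose blocking sets are close to those of a fixed $x$. The natural scale is
$$\operatorname{logit}t=\ln\frac t{1-t},\qquad d(t,t')=|\operatorname{logit}t-\operatorname{logit}t'| .$$

### 4.1 Two voters give two dimensions

For $u\in(0,1)^n$ and a party $T$, call $B\subseteq[0,1]^{[n]\times T}$ a *$u$-set* if membership of $y$ in $B$ depends only on which inequalities $y_{i,b}<u_i$ hold. Both $B(x)$ and $C(x)$ are $u(x)$-sets.

Let $\chi_t(w)=(\mathbf 1[w<t]-t)/\sqrt{t(1-t)}$. A $u$-set has an orthonormal expansion
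$$\mathbf 1_B(y)=\sum_{J\subseteq[n]\times T}\hat B(J)\prod_{(i,b)\in J}\chi_{u_i}(y_{i,b}).$$
If $v(B)>0$, sample a non-empty $J$ with probability $\hat B(J)^2/v(B)$. Let $\mathbf S_B$ be the set of voters that occur in $J$. If $y^*$ is obtained from a uniform $y$ by resampling the entries of voter $i$, then
$$\mathbb P[y\in B,\ y^*\notin B]=v(B)\,\mathbb P[i\in\mathbf S_B].\tag{4}$$

**Lemma 4.1.** *If $B$ is a $u$-set with $v(B)>0$ and $B'$ is a $u'$-set, then*
$$|B\triangle B'|\ge v(B)\;\mathbb E\Big[1-\exp\Big(-\max_{i\in\mathbf S_B}d(u_i,u_i')\Big)\Big].$$

*Proof.* For $t\le t'$ we have
$$\mathbb E[\chi_t\chi_{t'}]=\sqrt{\frac{t(1-t')}{t'(1-t)}}=e^{-d(t,t')/2}.$$
So conditioning on the comparisons with $u'$ maps $\chi_{u_i}$ to $e^{-d(u_i,u_i')/2}\chi_{u_i'}$. The squared $L^2$ distance from $\mathbf 1_B$ to its conditional expectation is therefore
$$\sum_J\hat B(J)^2\Big(1-\prod_{(i,b)\in J}e^{-d(u_i,u_i')}\Big).$$
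Since $\mathbf 1_{B'}$ is a function of these comparisons, $|B\triangle B'|$ is at least this sum. ∎

Monotonicity also prevents the champion's utilities from concentrating.

**Lemma 4.2.** *For all $u\in(0,1)^n$, $I\subseteq[n]$ and $r>0$,*
$$\rho\{x':d(u_i,u_i(x'))\le r\text{ for all }i\in I\}\le2(2r)^{|I|}.$$

*Proof.* The image of $\rho$ under $x'\mapsto u(x')$ is dominated by the measure with density $\psi(w)=\sum_a\mathbb P[A_a\mid U_a=w]$. This density is increasing, and its integral is at most $1+\delta\le2$.

Let $[t,t']$ be an interval with $d(t,t')=2r$. The fraction of the integral of a non-negative increasing function on $[0,1]$ that comes from $[t,t']$ is at most
$$\frac{t'-t}{1-t}=1-\frac{1-t'}{1-t}\le1-e^{-2r}\le2r .$$
Apply this to $\psi$ in each coordinate of $I$ in turn. ∎

Fix $x\in\mathcal G$, with blocking sets $B$ and $C$. For each $x'$ define
$$\alpha^+=\frac{|B'\setminus B|}{v(B)},\quad\alpha^-=\frac{|B\setminus B'|}{v(B)},\quad\beta^+=\frac{|C'\setminus C|}{v(C)},\quad\beta^-=\frac{|C\setminus C'|}{v(C)},$$
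and let $\alpha=\alpha^++\alpha^-$ and $\beta=\beta^++\beta^-$.

**Proposition 4.3.** *Let $0<t\le1/200$.*

1. *Both $\rho\{\alpha\le t\}$ and $\rho\{\beta\le t\}$ are at most $1000\,t$.*
2. *If $\rho\{\alpha\le t,\ \beta\le t\}>10^8t^2$, then some voter $i$ has $\mathbb P[\mathbf S_B=\{i\}]\ge0.9$ and $\mathbb P[\mathbf S_C=\{i\}]\ge0.9$.*

*Proof.* Call voter $i$ *steady* at $x'$ if $d(u_i(x),u_i(x'))\le200t$. Suppose $\alpha\le t$. Since $1-e^{-200t}\ge100t$, Lemma 4.1 and Markov's inequality show that all of $\mathbf S_B$ is steady with probability at least $0.99$. The same holds for $\beta$ and $\mathbf S_C$.

By Lemma 4.2, a fixed voter is steady on a set of mass at most $800t$. The set $\mathbf S_B$ is non-empty, and its law does not depend on $x'$. So Fubini's theorem gives $0.99\,\rho\{\alpha\le t\}\le800t$, and similarly for $\beta$. This proves part 1.

For part 2, sample $\mathbf S_B$ and $\mathbf S_C$ independently. Suppose their union contains two voters with probability at least $0.05$. Whenever $\alpha,\beta\le t$, the union then contains two voters and is entirely steady with probability at least $0.03$. Lemma 4.2 gives $0.03\,\rho\{\alpha,\beta\le t\}\le2(400t)^2$, contrary to the hypothesis.

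Hence $\sum_i\mathbb P[\mathbf S_B=\{i\}]\,\mathbb P[\mathbf S_C=\{i\}]>0.95$. Some $i$ must have $\mathbb P[\mathbf S_B=\{i\}]>0.95$. The other terms then sum to less than $0.05$, so $\mathbb P[\mathbf S_C=\{i\}]>0.9$. ∎

### 4.2 Non-crossing sets give one dimension

Define the *crossing* of $x'$ with $x$, and the *level* of a point $x'\in\mathcal G$, by
$$\xi=\alpha^-\beta^++\alpha^+\beta^-,\qquad\ell(x')=\operatorname{logit}|B'|+\operatorname{logit}|C'| .$$

**Lemma 4.4.** *Let $\lambda>0$ and $0<\gamma\le1/10$. Suppose $x'\in\mathcal G$ satisfies*
$$|\ell(x')-\ell(x)|\le\gamma,\qquad\alpha,\beta\ge\lambda,\qquad\xi\le\lambda\gamma/4 .$$
*Then $\alpha,\beta\le4\gamma$.*

*Proof.* The claim concerns only the four sets $B,B',C,C'$. Complementing all of them exchanges the signs $\pm$ and negates the levels. So we may assume $\alpha^+\ge\alpha/2$.

If $\beta^-\ge\beta/2$, then $\alpha\beta\le4\xi\le\lambda\gamma$, and hence $\alpha,\beta\le\gamma$.

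Otherwise $\alpha^+,\beta^+\ge\lambda/2$, and the bound on $\xi$ gives $\alpha^-,\beta^-\le\gamma/2$. As a function of $\operatorname{logit}t$, the number $t$ has derivative $t(1-t)$, and $\ln(t(1-t))$ is 1-Lipschitz. Therefore
$$1-e^{-d(t,t')}\le\frac{|t'-t|}{t(1-t)}\le e^{d(t,t')}-1 .$$
We have $|B'|-|B|=(\alpha^+-\alpha^-)v(B)$. By the left inequality, $\operatorname{logit}|B'|\ge\operatorname{logit}|B|-\gamma$, and the same holds for $C$. The sum of the two logits changes by at most $\gamma$, so each changes by at most $2\gamma$. The right inequality now gives $\alpha^+-\alpha^-\le e^{2\gamma}-1\le3\gamma$. Thus $\alpha\le4\gamma$, and likewise $\beta\le4\gamma$. ∎

### 4.3 Proof of Theorem 1.10

*Proof.* The theorem is trivial if $\nu=0$. Otherwise set
$$R=\ln\frac1s,\qquad\gamma=10^{-11}\,\frac sR,\qquad\eta=\frac{s\gamma}{3R},\qquad\lambda=\frac\eta{8000}.$$
Then $s^2\lambda\gamma\eta\gtrsim s^7/R^5\gtrsim\nu^{15}$. So for small $c_0$ we have
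$$\delta\le s^2\lambda\gamma\eta/2000 .\tag{5}$$

**Choosing $x$.** On $\mathcal G$ we have $|\ell|\le\ln\frac1{v(B)v(C)}\le R$. Partition $\mathcal G$ into at most $3R/\gamma$ bins, in each of which the level varies by at most $\gamma$. Bins of mass less than $\eta$ have total mass at most $s$. By Lemma 3.4, the other bins have total mass at least $s$.

Apply Lemma 3.3 to both terms of $\xi$ and average over these bins. We find $x$ in a bin of mass at least $\eta$ with $v(B)v(C)\int\xi\,d\rho(x')\le98\delta/s$. Thus $\int\xi\,d\rho\le98\delta/s^2$.

**Finding the voter.** By Markov's inequality and (5), $\rho\{\xi>\lambda\gamma/4\}\le\eta/4$. By Proposition 4.3, $\rho\{\min(\alpha,\beta)\le\lambda\}\le\eta/4$. Lemma 4.4 applies to all other points in the bin of $x$. So the set $\mathcal N=\{x':\alpha,\beta\le4\gamma\}$ satisfies
$$\rho(\mathcal N)\ge\eta/2=10^{11}\gamma^2/6>10^8(4\gamma)^2 .$$
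Let $i$ be the voter given by part 2 of Proposition 4.3.

**Counting her options.** Let $(y,z)$ be uniform, and obtain $(y^*,z^*)$ by resampling the entries of voter $i$. For $x'\in\mathcal N$, identity (4) gives
$$\mathbb P[y\in B',\ y^*\notin B']\ge0.9\,v(B)-|B\triangle B'|\ge v(B)/2 .$$
The same holds for $C'$, and the two events are independent. So both occur with probability at least $s/4$.

When they do, consider the profiles given by
$$(x',y^*,z^*),\qquad(x',y,z^*),\qquad(x',y^*,z).$$
They differ only in the ballot of voter $i$. By Lemma 3.2, the rule $f^{(i)}$ elects members of parties 1, 2 and 3 at them, unless one of the three points lies in $K(x')$ or has $f\ne f^{(i)}$. Apart from these exceptions, $|H_i|\ge3$.

Without the conditioning on the two events, each of the three points is uniform given $x'$. Integrating over $\mathcal N$ with respect to $\rho$, which is dominated by the uniform measure, we obtain
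$$p_i\ge\frac\eta2\cdot\frac s4-3\cdot24\delta-3\delta\gtrsim\frac{s^3}{R^2}\gtrsim\nu^7 .\qquad∎$$

## 5 From three options to dictatorship

This section proves Theorem 1.11 and Proposition 1.12. No assumption on $\delta$ is made.

### 5.1 A spectral gap for resampling

Consider functions on $S_k^m$, for any number $m$ of voters. Let $E_a$ be the conditional expectation given every voter's set $L_a$. Let $E_{ab}$ be the conditional expectation given every voter's preference between $a$ and $b$. Write $D_a(g)=\|g-E_ag\|_2^2$.

**Lemma 5.1.** *For distinct alternatives $a,b,c$ and every $g$,*
$$\|g-E_{ab}g\|_2^2\le2\big(D_a(g)+D_b(g)\big),\qquad\operatorname{Var}[g]\le6\big(D_a(g)+D_b(g)+D_c(g)\big).$$

*Proof.* First take one voter, and condition on $a$ being ranked above $b$. For $T\subseteq[k]\setminus\{a,b\}$,
$$E_a\mathbf 1[T\subseteq L_b]=\frac{\mathbf 1[T\subseteq L_a]}{|T|+1},\qquad E_b\mathbf 1[T\cap L_a=\emptyset]=\frac{\mathbf 1[T\cap L_b=\emptyset]}{|T|+1}.$$
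These hold because the alternatives below $a$, and respectively those above $b$, are in uniformly random order.

By inclusion–exclusion, $\mathbf 1[T\cap L=\emptyset]$ equals $(-1)^{|T|}\mathbf 1[T\subseteq L]$ plus terms indexed by proper subsets of $T$. So on functions of $L_a$, the operator $E_aE_b$ is triangular in the basis $\mathbf 1[T\subseteq L_a]$, with diagonal entries $(|T|+1)^{-2}$. Hence the self-adjoint operator $E_aE_bE_a$ has norm at most $1/4$ on functions of conditional mean zero.

The case of $b$ above $a$ is symmetric. So $\|E_aE_b-E_{ab}\|\le1/2$ for one voter. Thus $E_aE_b$ is the identity on the range of $E_{ab}$, and it maps the orthogonal complement to itself with norm at most $1/2$. Taking tensor powers gives the same bound for $m$ voters.

A voter's preferences on $\{a,b\}$ and on $\{a,c\}$ have correlation $1/3$. The same tensor argument gives $\|E_{ab}E_{ac}-\mathbb E\|\le1/3$.

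Finally, let $P_1,P_2$ be orthogonal projections whose ranges contain that of a projection $P_0$, and suppose $\|P_1P_2-P_0\|\le r$. Unit vectors in the ranges of $P_1-P_0$ and $P_2-P_0$ have inner product at most $r$. So $\|P_1+P_2-2P_0\|\le1+r$, which gives
$$\|g-P_1g\|_2^2+\|g-P_2g\|_2^2\ge(1-r)\|g-P_0g\|_2^2 .$$
Applying this to $(E_a,E_b,E_{ab})$ proves the first claim. Applying it to $(E_{ab},E_{ac},\mathbb E)$ and using the first claim twice proves the second. ∎

### 5.2 Proof of Theorem 1.11

*Proof.* Write $F(\pi,\tau)=\mathrm{top}_{H(\tau)}(\pi)$ for $f^{(i)}$, where $\pi$ is the ballot of voter $i$ and $\tau$ lists the other ballots. For non-empty sets $H,H'$ put
$$J(H,H')=\frac{|H\triangle H'|}{|H\cup H'|}=\mathbb P_\pi[\mathrm{top}_H(\pi)\ne\mathrm{top}_{H'}(\pi)].$$

**Option sets are stable.** Let $\tau^a$ be obtained by resampling $\tau$ conditionally on all the sets $L_a(\tau_j)$. This does not affect membership in $A_a$. Since $\sum_a\mathbb P[A_a\triangle\{F=a\}]\le2\delta$, we have
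$$\sum_a\mathbb P\big[\text{exactly one of }F(\pi,\tau),\,F(\pi,\tau^a)\text{ equals }a\big]\le4\delta .\tag{6}$$

Fix $H=H(\tau)$ and $H'=H(\tau^a)$, with $a\in H$. If $a\notin H'$, the event in (6) has probability $1/|H|$ over $\pi$. If $a\in H'$, it has probability
$$\frac1{|H|}+\frac1{|H'|}-\frac2{|H\cup H'|}=\frac1{|H\cup H'|}\left(\frac{|H'\setminus H|}{|H|}+\frac{|H\setminus H'|}{|H'|}\right).$$
In both cases the probability is at least $J(H,H')/(2|H|)$. Indeed, if $|H'|\le|H|$ we use both terms, and otherwise $|H'\setminus H|\ge|H\triangle H'|/2$. Therefore
$$\sum_a\mathbb E\left[\frac{\mathbf 1[a\in H(\tau)]}{|H(\tau)|}\,J\big(H(\tau),H(\tau^a)\big)\right]\le8\delta .\tag{7}$$

**Signatures.** Draw independent uniform ballots $\pi_1,\pi_2,\pi_3$. The *signature* of $\tau$ is
$$\mathrm{sig}(\tau)=\big(F(\pi_1,\tau),F(\pi_2,\tau),F(\pi_3,\tau)\big).$$
Given $\tau$, its entries are independent and uniform in $H(\tau)$.

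Replace $\tau$ by $\tau^a$, where $a$ is the first entry of the signature. By (6), the first entry changes with probability at most $4\delta$. By (7), each other entry changes with probability at most $8\delta$, since $\pi_2$ and $\pi_3$ are independent of $(\pi_1,\tau,\tau^a)$. The same reasoning applies when $a$ is the second or the third entry.

For $b\in[k]^3$, let $g_b$ be the indicator of $\{\tau:\mathrm{sig}(\tau)=b\}$. Then $D_a(g_b)=\mathbb P[\mathrm{sig}(\tau)=b,\ \mathrm{sig}(\tau^a)\ne b]$. So we have shown that
$$\mathbb E_{\pi_1,\pi_2,\pi_3}\sum_bD_{b_j}(g_b)\le20\delta\qquad(j=1,2,3).$$
Apply Lemma 5.1 to each $g_b$ for which $b$ has distinct entries, and sum. With $\tau'$ an independent copy of $\tau$, this gives
$$\mathbb P\big[\mathrm{sig}(\tau)\text{ has distinct entries and }\mathrm{sig}(\tau')\ne\mathrm{sig}(\tau)\big]\le360\delta .\tag{8}$$

**Conclusion.** Fix $\tau$ with $|H(\tau)|\ge3$. The probability that the two signatures differ in the first entry is the distance from $F$ to the dictatorship $\mathrm{top}_{H(\tau)}(\sigma_i)$. This distance is at least $\varepsilon-\delta$. Given $\pi_1$ and $\tau'$, the entries of $\mathrm{sig}(\tau)$ are distinct with probability at least $2/9$. So (8) yields $\frac29p_i(\varepsilon-\delta)\le360\delta$, and hence $p_i\varepsilon\le1621\delta$. ∎

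### 5.3 Proof of Proposition 1.12

*Proof.* Let $g=\mathbf 1_{A_1}$, so that $D_1(g)=0$. Outside the event $\mathcal E\cup\{f\ge3\}$, the function $g$ agrees with $1-\mathbf 1_{A_2}$. Hence $D_2(g)\le\nu+\delta$. Put $\bar g=E_{12}\,g$. By Lemma 5.1,
$$\mathbb P\big[g\ne\mathbf 1[\bar g\ge\tfrac12]\big]=\mathbb E\min\{\bar g,1-\bar g\}\le2\|g-\bar g\|_2^2\le4(\nu+\delta).$$

Exchanging 1 and 2 in a ballot that ranks 2 higher is a bijection that enlarges $L_1$. So $\bar g$ is increasing in the set of voters who prefer 1 to 2. The rule that elects 1 when $\bar g\ge1/2$, and 2 otherwise, is therefore strategyproof. Its distance from $f$ is at most $5(\nu+\delta)$. ∎

## A Technical lemmas

*Proof of Lemma 1.7.* Each of $\Delta$, $N$, $M$ and $nq$ is a sum over $i$ of an average over $\sigma_{-i}$ of the same quantity for the one-voter rule $f(\cdot,\sigma_{-i})$. So we may assume $n=1$. In each case we find a set $H$ such that $f$ is close to $\mathrm{top}_H$. We use the following observation:

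$(*)$ If $f(\pi)\ne\mathrm{top}_H(\pi)$, then either $f(\pi)\notin H$, or $\pi$ ranks some member of $H$ above $f(\pi)$.

**The bound by $N$.** Let $H$ be the range of $f$. Then $f(\pi)\ne\mathrm{top}_H(\pi)$ exactly when $\pi$ is manipulable.

**The bound by $M$.** Let $\mu_a=\mathbb P[f=a]$ and $H=\{a:\mu_a\ge1/(2k)\}$. We have
$$M(f)=\sum_a\mu_a\,\mathbb P[\pi\text{ ranks }a\text{ above }f(\pi)].$$
So the second case of $(*)$ has probability at most $2kM(f)$. An alternative $a\notin H$ is ranked first but not elected with probability at least $1/k-\mu_a\ge1/(2k)$. Hence $\sum_{a\notin H}\mu_a\le2kM(f)$, which bounds the first case.

**The bound by $q$.** Call an exchange of adjacent positions *bad* if it is profitable in one of its two directions. A uniform ranking has at most $2kq$ bad exchanges in expectation.

Suppose an exchange takes $\pi$ to $\pi'$, does not move $a=f(\pi)$ down, and changes the winner to $b$. Either $\pi$ ranks $b$ above $a$, or $\pi'$ ranks $a$ above $b$. In both cases the exchange is bad.

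Let $r_a$ be the probability that $a$ is elected given that it is ranked first, and let $H=\{a:r_a\ge1/2\}$. Let $Z$ be the set of rankings whose first alternative is elected but lies outside $H$, or lies in $H$ but is not elected.

Any fixed permutation of positions $2,\dots,k$ is a product of adjacent exchanges in which each exchange is used at most $k$ times. Starting from a uniform ranking, every intermediate ranking is uniform. Averaging over these permutations gives $\mathbb E_a[r_a(1-r_a)]\le2k^2q$. Hence $\mathbb P[Z]=\mathbb E_a\min\{r_a,1-r_a\}\le4k^2q$.

In the first case of $(*)$, move $f(\pi)$ to the top by adjacent exchanges. In the second case, move the higher member of $H$ to the top. The alternative $f(\pi)$ never moves down. So we either meet a bad exchange or end in $Z$.

For each starting position, these moves preserve the uniform measure. A union bound over the $k$ positions shows that the two cases have total probability at most $k(2kq+4k^2q)\le5k^3q$. If $H$ is non-empty, this bounds the distance from $f$ to $\mathrm{top}_H$. If $H$ is empty, the first case always holds, so $5k^3q\ge1\ge\Delta(f)$. ∎
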